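\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\hD{\mathsf D}
\newcommand\BB{\mathcal B}
\newcommand\mean[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\len{length}

\begin{document}
\title[Small eigenvalues on one-forms under a Ricci bound]{Optimal rates for the small eigenvalues on one-forms of collapsing manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider closed $n$-manifolds of volume $v$, with a lower bound on the Ricci curvature and an upper bound on the diameter. We prove that the $k$th positive eigenvalue of the Hodge Laplacian on one-forms is at least a constant times $v^{\max\{2,n-k-2\}/k}$, up to a logarithm when $n-k=4$, and that at most $n-1$ positive eigenvalues can be small. Examples with bounded Ricci curvature show that the exponent is optimal for $k=1$ and for all $k\le n-3$. In particular, the optimal exponent for the first eigenvalue is $\max\{2,n-3\}$.
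\end{abstract}

\maketitle

\section{Introduction}
It has been known since the work of Colbois and Courtois~\cite{CC90} that positive eigenvalues of the Hodge Laplacian may tend to zero when a manifold collapses with bounded curvature and diameter. Nothing of the kind happens for functions~\cite{LY80}. A basic problem is to find how fast these eigenvalues can decay in terms of the volume; see~\cite[Question 1.3]{Ja1}.

Here we study that problem for one-forms on a closed connected Riemannian manifold $M$ of dimension $n\ge3$ and volume $v$, such that
\begin{equation}\label{e:class}
\Ric\ge-(n-1),\qquad\diam M\le D.
\end{equation}
We write $\lambda_1\le\lambda_2\le\cdots$ for the positive eigenvalues of the Hodge Laplacian on one-forms, repeated according to multiplicity.

Let us first review what is available. If the sectional curvature is bounded on both sides, lower bounds in the noncollapsed case are given in~\cite{CC90,Ma}, and a Cheeger inequality for coexact one-forms in~\cite{BC}. Under the same curvature hypothesis, the small eigenvalues are counted in~\cite{Lo1}, and those of a circle bundle collapsing to its base are shown in~\cite{CC00} to be of order $v^2$. Jammes~\cite{Ja2} proved $\lambda_1\ge cv^2$ for principal torus bundles collapsing to a fixed base, and asked to which other families such a bound extends. Examples of small eigenvalues under a lower sectional curvature bound are studied in~\cite{Lo2}.

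For Ricci curvature, Honda and Mondino~\cite{HM} used a compactness argument to obtain $\lambda_1\ge c(D,v_0)$ when $n\le4$, $|\Ric|\le1$ and $v\ge v_0$. They conjectured a bound of this form under~\eqref{e:class} in every dimension. Such a bound is proved in~\cite{BMT} when the injectivity radius is bounded below as well. Neither result gives a rate as $v\to0$.

We determine the rate. Theorem~\ref{t:main} below states that, with $c=c(n,D)>0$ and $1\le k\le n-1$,
\begin{equation}\label{e:main}
\lambda_k\ge c\begin{cases}
v^{2/k}&\text{if }n-k\le3,\\
v^{2/k}/\log(2+1/v)&\text{if }n-k=4,\\
v^{(n-k-2)/k}&\text{if }n-k\ge5,
\end{cases}
\qquad\text{and}\qquad\lambda_n\ge c.
\end{equation}
The power of $v$ is optimal for $k=1$ and for every $k\le n-3$, even if $|\Ric|\le n-1$. Thus the bound $\lambda_1\ge cv^2$ holds throughout the class~\eqref{e:class} when $n\le4$, and it fails when $n\ge6$. The conjecture of~\cite{HM} is a qualitative consequence of the case $k=1$.

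One step of our proof (Lemma~\ref{l:local}) is a weighted estimate like that of Guzm\'an, Madureira, Sarkis and Walker~\cite{GMSW}, who analyze finite elements on a surface with a region of high curvature. They integrate the Bochner formula against a weight, so that curvature is felt only where the weight lives. They then combine this estimate with a global one, by splitting at a threshold distance and grading the length scale. Our argument has a similar splitting, for a different curvature. A large multiple $A$ of an eigenform is a connection on $M\times\R$, and its curvature $dA$ may be huge on a small set. Weighted Bochner identities let us replace the maximum of $|dA|$ by its means over a graded family of balls. We bound these means by a distance-weighted estimate below a threshold radius, and by the global energy above it.

The link with the volume is a Bishop--Gromov inequality for the holonomy of $A$ (Theorem~\ref{t:BG}), which is the main new tool. For closed $A$ it is close in spirit to Anderson's count of short loops in a covering space~\cite{An1}. Our forms are not closed, and we replace the covering by a diffusion. The horizontal Bochner formula we use is of the type found in~\cite{BG}. The use of entropy, Fisher information and first moments goes back to Nash~\cite{Na}; see also~\cite{Ni}. We also use Ruzsa's covering argument and the large Fourier spectrum of a set, both standard in additive combinatorics~\cite{TV}.

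Section~\ref{s:prelim} contains notation and the horizontal calculus. In Section~\ref{s:weighted} we derive the weighted estimates and the comparison theorem. In Section~\ref{s:graded} we split the scales and prove~\eqref{e:main}. The examples are given in Section~\ref{s:examples}, and a regularity lemma is left to an appendix.

\section{Preliminaries}\label{s:prelim}
We assume~\eqref{e:class} with $D\ge1$, which is no restriction. The letters $C$ and $c$ stand for positive constants depending only on $n$ and $D$, and their values may change from line to line. We write $|E|$ for the measure of a set $E$, $\mean{\phi}{E}$ for the mean of $\phi$ over $E$, and $\delta$ for the codifferential. Balls are open and paths are piecewise smooth.

We use the following classical facts. By the Bishop--Gromov theorem,
\begin{equation}\label{e:BG}
\frac{|B(x,R)|}{R^n}\le C\frac{|B(x,r)|}{r^n},\qquad|B(x,r)|\le Cr^n,\qquad0<r\le R\le16D.
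\end{equation}
In particular $v\le C$. The kernel of $P_t=e^{t\Delta}$ satisfies~\cite{LY86,SC}
\begin{equation}\label{e:gauss}
\frac{c\,e^{-C\dist(x,y)^2/t}}{|B(x,\sqrt t)|}\le p_t(x,y)\le\frac{Ce^{-c\dist(x,y)^2/t}}{|B(x,\sqrt t)|},\qquad0<t\le1.
\end{equation}
These bounds give $\int\dist(x,y)^2p_t(x,y)\,dy\le Ct$, and therefore
\begin{equation}\label{e:baseent}
-\int_Mp_t(x,y)\log p_t(x,y)\,dy\ge\log|B(x,\sqrt t)|-C,\qquad0<t\le1.
\end{equation}
The positive eigenvalues on functions, and hence those on exact one-forms, are at least some $c_0=c_0(n,D)\in(0,1]$; see~\cite{LY80}. Finally, an eigenform $\alpha$ of degree one with eigenvalue at most $1$ satisfies~\cite{Ga,Li}
\begin{equation}\label{e:sup}
\|\alpha\|_{L^\infty}^2\le C\mean{|\alpha|^2}{M}.
\end{equation}

Fix $1\le k\le n$. We grade the radii by $r_j=2^{1-j}D$, $j\in\mathbb N_0$, so that $B(x,r_0)=M$. For a smooth $\R^k$-valued two-form $G$ and $J\subset\mathbb N_0$, let
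\begin{gather*}
[G]_{x,J}=\sum_{j\in J}r_j^2\mean{|G|}{B(x,r_j)}+\biggl(\sum_{j\in J}r_j^4\mean{|G|^2}{B(x,r_j)}\biggr)^{1/2},\\
\|G\|_*=\sup_{x\in M}[G]_{x,\mathbb N_0}+\|\delta G\|_{L^\infty}.
\end{gather*}
The quantity $[G]_{x,J}$ is subadditive in $J$.

\begin{lemma}\label{l:kato}
For every $x\in M$,
\[
\int_0^1P_t|G|(x)\,dt+\biggl(\int_0^1t\,P_t(|G|^2)(x)\,dt\biggr)^{1/2}\le C\|G\|_*.
\]
\end{lemma}
\begin{proof}
Let $t\le1$ and let $i$ be the largest index with $r_i\ge\sqrt t$. By~\eqref{e:BG} and~\eqref{e:gauss}, we have $p_t(x,\cdot)\le C/|B(x,r_i)|$ on $B(x,r_i)$, and $p_t(x,\cdot)\le C/|B(x,r_j)|$ on $B(x,r_j)\setminus B(x,r_{j+1})$ for $j<i$. Hence
\[
P_t\phi(x)\le C\sum_{r_j\ge\sqrt t}\mean{\phi}{B(x,r_j)}\qquad\text{for }\phi\ge0.
\]
Take $\phi=|G|$ and $\phi=|G|^2$, and integrate in $t$.
\end{proof}

Let $A=(A^1,\dots,A^k)$ be a smooth $\R^k$-valued one-form and let $G=dA$. Its holonomy sets are
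\[
S_x(r)=\Bigl\{\int_\gamma A:\ \gamma\text{ a loop at }x,\ \len\gamma\le r\Bigr\}\subset\R^k.
\]
They are symmetric, contain $0$, and satisfy $S_x(r)+S_x(r')\subset S_x(r+r')$. We call a subset of $\R^k$ \emph{separated} if its points are at mutual distance at least $1$. Let $N_x(r)$ be the largest cardinality of a separated subset of $S_x(r)$. Then $S_x(r)$ is covered by $N_x(r)$ unit balls, and
\begin{equation}\label{e:Nupper}
1\le N_x(r)\le C(1+r\|A\|_{L^\infty})^k.
\end{equation}

{\bf Assumption}: {\it Until the end of Section~\ref{s:weighted}, the form $A$ satisfies
\begin{equation}\label{e:small}
\|dA\|_*\le\epsilon_0,
\end{equation}
where $\epsilon_0=\epsilon_0(n,D)\in(0,1]$ is fixed in the proof of Lemma~\ref{l:shift}.}

\subsection{Horizontal calculus}
We denote points of $M\times\R^k$ by $(y,z)$ and write $\partial_\mu=\partial/\partial z_\mu$. Latin indices refer to an orthonormal frame of $M$, and repeated indices are summed. On tensor fields of $M$ that depend on $z$, set
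\[
\hD_i=\nabla_i+A^\mu_i\partial_\mu,\qquad L=\hD_i\hD_i.
\]
One may integrate $\hD_i$ by parts with respect to $dy\,dz$. The horizontal lift of a path $\gamma$ is defined by $z'=A(\gamma')$, and $\hD U(\gamma')$ is the derivative of a function $U$ along this lift. Direct computation gives
\begin{equation}\label{e:comm}
\hD_i\hD_jU-\hD_j\hD_iU=G^\mu_{ij}\partial_\mu U.
\end{equation}
On one-forms, the commutator contains the Riemann tensor in addition. Commuting twice, we find
\[
L\hD_jU-\hD_jLU=\Ric_{ji}\hD_iU+2G_{ij}^\mu\hD_i\partial_\mu U-(\delta G^\mu)_j\partial_\mu U.
\]
Thus $\Gamma_2(U):=\frac12L|\hD U|^2-\hD U\cdot\hD LU$ obeys the Bochner formula
\begin{equation}\label{e:bochner}
\Gamma_2(U)=|\hD^2U|^2+\Ric(\hD U,\hD U)+2G^\mu_{ij}\,\hD_i\partial_\mu U\,\hD_jU-(\delta G^\mu\cdot\hD U)\,\partial_\mu U.
\end{equation}

Next we construct the weight. With $\operatorname{sinc}s=(\sin s)/s$, let $q$ be the probability density on $\R$ proportional to $\operatorname{sinc}^4(\kappa s)+\operatorname{sinc}^4(\kappa s+1)$, and let $Q(z)=\prod_\mu q(z_\mu)$. We fix $\kappa=\kappa(n)$ so large that
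\begin{equation}\label{e:Qmoment}
\int_{\R^k}|z|Q(z)\,dz\le\frac1{40}.
\end{equation}
The function $q$ is comparable to $(1+|s|)^{-4}$, it satisfies $|q'|\le Cq$, and its Fourier transform is supported in $[-4\kappa,4\kappa]$.

Let $X_t$ be the Brownian motion with generator $\Delta$ started at $x$, and let $Z_t=\int_0^tA\circ dX$ be the Stratonovich integral. The pair $(X_t,Z_t)$ has generator $L$. Let $\xi$ be independent of $X$, with density $Q$. Our weight is the density $u_t(y,z)$ of $(X_t,Z_t+\xi)$. By Lemma~\ref{l:reg} in the appendix, it is a smooth positive solution of $\partial_tu=Lu$, and
\begin{equation}\label{e:u}
\int_{\R^k}u_t(y,z)\,dz=p_t(x,y),\qquad|\partial_\mu u_t|\le Cu_t,\qquad\sum_{s\in\Sigma}u_t(y,z+s)\le Cp_t(x,y)
\end{equation}
for every separated set $\Sigma$. The same lemma justifies the integrations by parts and the differentiations under the integral sign that follow.

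\section{Weighted estimates and volume comparison for the holonomy}\label{s:weighted}
Integrals with no indicated domain are taken over $M\times\R^k$. For a fixed starting point $x$, the entropy and the Fisher information are
\[
H(t)=-\int u_t\log u_t,\qquad I(t)=H'(t)=\int|\hD\log u_t|^2u_t.
\]
The first lemma shows that the entropy grows no faster than in dimension $n$. It is essential that the coefficient is exactly $n/2$.

\begin{lemma}[Weighted Bochner estimate for the connection]\label{l:entropy}
For $0<s\le t\le1$,
\begin{equation}\label{e:entropy}
I(t)\le\frac Ct,\qquad H(t)-H(s)\le\frac n2\log\frac ts+C.
\end{equation}
\end{lemma}
\begin{proof}
Let $f=\log u$. Since $\partial_tf=Lf+|\hD f|^2$, integration by parts gives $I=-\int(Lf)u$ and $I'=-2\int\Gamma_2(f)u$. In the third term of~\eqref{e:bochner} we use $u\hD f=\hD u$, integrate by parts and apply~\eqref{e:comm}:
\begin{align*}
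2\int G^\mu_{ij}\,\hD_i\partial_\mu f\,\hD_ju
&=2\int\partial_\mu f\,(\delta G^\mu\cdot\hD u)-2\int\partial_\mu f\,G^\mu_{ij}\hD_i\hD_ju\\
&=2\int\partial_\mu f\,(\delta G^\mu\cdot\hD f)\,u-\int G^\mu_{ij}G^\nu_{ij}\,\partial_\mu f\,\partial_\nu f\,u.
\end{align*}
By~\eqref{e:u}, $|\partial_\mu f|\le C$, and the last integral is at most $CP_t(|G|^2)(x)$. Since $|\delta G|\le1$, the terms containing $\delta G$ are bounded by $C\sqrt I$. Moreover, $\int|\hD^2f|^2u\ge\frac1n\int(Lf)^2u\ge I^2/n$. Hence
\[
I'\le-\frac2nI^2+2(n-1)I+C\sqrt I+CP_t(|G|^2)(x)\le-\frac2n\Bigl(I-\frac{n^2}2\Bigr)^2+g(t),
\]
where $g(t)=C\bigl(1+P_t(|G|^2)(x)\bigr)$. The function $\varphi(t)=t^2(I-n^2/2)-nt/2$ then satisfies
\[
\varphi'\le-\frac{2\varphi^2}{nt^2}+t^2g.
\]

We claim that $\liminf_{t\to0}\varphi\le0$. Otherwise $\varphi$ is bounded below by a positive number near $0$. As $g$ is bounded for the given smooth $A$, we would have $(1/\varphi)'\ge1/(nt^2)$ near $0$. This contradicts $1/\varphi>0$, because $t^{-2}$ is not integrable at $0$.

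It follows that $\varphi(t)\le\int_0^t\tau^2g(\tau)\,d\tau$, that is,
\[
I(t)\le\frac n{2t}+\frac{n^2}2+\frac1{t^2}\int_0^t\tau^2g(\tau)\,d\tau.
\]
By Lemma~\ref{l:kato}, $\int_0^1\tau g(\tau)\,d\tau\le C$. So the last term is at most $C/t$ and, by Fubini's theorem, its integral over $(0,1)$ is at most $C$. This gives both estimates.
\end{proof}

We now show that the weight hardly changes when it is translated by the holonomy of a short loop.

\begin{lemma}\label{l:shift}
If $\epsilon_0$ is small enough, then for $0<t\le1$, $r>0$ and $s\in S_x(r)$,
\begin{equation}\label{e:shift}
\int|u_t(y,z+s)-u_t(y,z)|\,dy\,dz\le\frac{Cr}{\sqrt t}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi\in C_c^\infty(M\times\R^k)$ with $|\phi|\le1$. Letting the starting point vary, put
\[
U(t,x,z)=\E_x\,\phi(X_t,z+Z_t+\xi).
\]
Then $|U|\le1$. By Lemma~\ref{l:reg}, $U$ solves $\partial_tU=LU$, has bounded derivatives for $0\le t\le1$, and has Fourier support in $[-4\kappa,4\kappa]^k$ with respect to $z$. The components of $\hD U$ have the same Fourier support. Bernstein's inequality for band-limited functions gives
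\[
|\partial_\mu U|\le C,\qquad\sup_z|\hD\partial_\mu U|\le C\sup_z|\hD U|.
\]

Let $m<\infty$ be the supremum of $t|\hD U|^2$ over $[0,1]\times M\times\R^k$, and let $\Phi=t|\hD U|^2+nU^2$. From~\eqref{e:bochner} we get, for $t\le1$,
\begin{align*}
(\partial_t-L)\Phi&=(1-2n)|\hD U|^2-2t\,\Gamma_2(U)\\
&\le-|\hD U|^2+Cm|G|+C|\hD U|\le Cm|G|+C.
\end{align*}
It\^o's formula and Lemma~\ref{l:kato} yield
\[
\Phi(t,x,z)\le C+Cm\int_0^1P_\tau|G|(x)\,d\tau\le C+C\epsilon_0m.
\]
We fix $\epsilon_0$ so that the last term is at most $m/2$. Then $m\le C$.

A loop at $x$ with holonomy $-s$ lifts to a horizontal path from $(x,0)$ to $(x,-s)$. Therefore $|U(t,x,-s)-U(t,x,0)|\le Cr/\sqrt t$, and~\eqref{e:shift} follows by taking the supremum over $\phi$.
\end{proof}

To bound the entropy from above we use, for $0<r\le1$, the metric
\[
\varrho_r\bigl((y,z),(y',z')\bigr)=\inf_\gamma\Bigl(\frac{\len\gamma}r+\Bigl|z'-z-\int_\gamma A\Bigr|\Bigr),
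\]
where $\gamma$ runs over the paths from $y$ to $y'$. It is a length metric, since the expression in parentheses is the cost of a horizontal path followed by a vertical segment. It is invariant under translations in $z$. Let $\BB_r(x,m)$ be its ball of radius $m$ about $(x,0)$, and let $\Theta_r=\sup_x|\BB_r(x,4)|/|\BB_r(x,1)|$.

\begin{lemma}\label{l:balls}
We have $\Theta_r\le C\sup_xN_x(8r)/N_x(r/4)$ and, for integers $m\ge1$,
\begin{equation}\label{e:balls}
c\,|B(x,r)|\,N_x\bigl((m-\tfrac34)r\bigr)\le|\BB_r(x,m)|\le C\,\Theta_r^{m-1}|B(x,r)|\,N_x(2r).
\end{equation}
\end{lemma}
\begin{proof}
Let $y\in B(x,r/4)$. Follow a loop at $x$ of length at most $(m-\frac34)r$, and then a fixed minimal geodesic to $y$. This shows that the fiber of $\BB_r(x,m)$ over $y$ contains $N_x((m-\frac34)r)$ disjoint balls of radius $1/2$. The lower bound follows from~\eqref{e:BG}.

The integrals of $A$ along two paths from $x$ to $y$ of length less than $mr$ differ by an element of $S_x(2mr)$. So each fiber of $\BB_r(x,m)$ is covered by $N_x(2mr)$ balls of radius $m+1$. Thus $|\BB_r(x,m)|\le C|B(x,r)|N_x(2mr)$ for $m\le4$. This gives the bound for $\Theta_r$ and the upper bound for $m=1$.

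It remains to check that $|\BB_r(x,m+1)|\le\Theta_r|\BB_r(x,m)|$. This is clear for $m=1$. For $m\ge2$, choose a maximal subset of $\BB_r(x,m-1)$ with mutual distances at least $2$. The unit balls about its points are disjoint and lie in $\BB_r(x,m)$. Since $\varrho_r$ is a length metric, the concentric balls of radius $4$ cover $\BB_r(x,m+1)$.
\end{proof}

The three lemmas combine into the comparison theorem.

\begin{theorem}\label{t:BG}
Assume~\eqref{e:small}. Then, for all $x\in M$ and $0<r\le R\le16D$,
\begin{equation}\label{e:holBG}
N_x(R)\frac{|B(x,R)|}{R^n}\le C\,N_x(r)\frac{|B(x,r)|}{r^n}.
\end{equation}
\end{theorem}
\begin{proof}
Let $\Lambda=\Lambda(n,D)\ge1$ be a large constant, chosen below, and let $r_*=1/(2\Lambda)$. Set
\[
V(r)=N_x(r)|B(x,r)|,\qquad b=\sup\Bigl\{\log\frac{N_y(2r)}{N_y(r)}:\ y\in M,\ 0<r\le r_*\Bigr\}.
\]
By~\eqref{e:Nupper}, $b$ is finite. We compare $H$ with $\log V$ up to errors $C+b/4$, and then absorb $b$.

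\emph{Lower bound for the entropy.} Let $t\le1$, $r>0$, $a>0$, and write $\bar u=u_t/p_t(x,\cdot)$. Probabilities and expectations refer to the measure $u_t\,dy\,dz$. Let $\Sigma\subset S_x(r)$ be separated, with $N=N_x(r)$ elements. Every fiber of the set $E=\{\bar u>e^a/N\}$ has measure at most $Ne^{-a}$. Averaging~\eqref{e:shift} over $\Sigma$ and using~\eqref{e:u}, we obtain
\begin{equation}\label{e:tail}
\Prob\Bigl(\bar u>\frac{e^a}{N_x(r)}\Bigr)\le\frac1N\sum_{s\in\Sigma}\int_Eu_t(y,z+s)\,dy\,dz+\frac{Cr}{\sqrt t}\le Ce^{-a}+\frac{Cr}{\sqrt t}.
\end{equation}
Now let $r\le2r_*$, $t=\Lambda^2r^2$ and $Y=\log(N_x(r)\bar u)$. For $j\ge0$ we have $N_x(2^{-j}r)\ge e^{-jb}N_x(r)$. Hence~\eqref{e:tail}, applied with $2^{-j}r$ and $a+j$, gives
\[
\Prob\bigl(Y>a+j(b+1)\bigr)\le Ce^{-a-j}+C2^{-j}/\Lambda.
\]
Summing over $j$, we get $\E Y\le a+C(b+1)(e^{-a}+1/\Lambda)$, where $C$ does not depend on $a$ or $\Lambda$. For $a$ and $\Lambda$ large, this is at most $a+(b+1)/4$. Since $H(t)=-\E\log p_t-\E\log\bar u$, inequality~\eqref{e:baseent} implies
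\begin{equation}\label{e:Hlower}
H(\Lambda^2r^2)\ge\log V(r)-C-b/4,\qquad0<r\le2r_*.
\end{equation}

\emph{Upper bound for the entropy.} Let $r\le r_*/4$ and $\psi=\varrho_r((x,0),\cdot)$. This function is Lipschitz, with $|\hD\psi|\le1/r$ almost everywhere. By~\eqref{e:entropy},
\[
\frac d{dt}\int\psi u_t=-\int\hD\psi\cdot\hD u_t\le\frac{\sqrt{I(t)}}r\le\frac C{r\sqrt t}.
\]
As $t\to0$, the integral $\int\psi u_t$ tends to $\E\psi(x,\xi)$, which is at most $1/40$ by~\eqref{e:Qmoment}. If $\Lambda$ is large, we conclude that $\E\psi\le1/20$ at $t=r^2/\Lambda^2$. We now fix $\Lambda$.

At this time $t$, let $\pi_j=\Prob(j\le\psi<j+1)$. Then $\sum_jj\pi_j\le1/20$, and so $-\sum_j\pi_j\log\pi_j\le C$. Jensen's inequality on each set $\{j\le\psi<j+1\}$, together with~\eqref{e:balls}, gives
\begin{align*}
H(t)&\le-\sum_j\pi_j\log\pi_j+\sum_j\pi_j\log|\BB_r(x,j+1)|\\
&\le C+\log\bigl(|B(x,r)|N_x(2r)\bigr)+\tfrac1{20}\log\Theta_r.
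\end{align*}
Lemma~\ref{l:balls} also gives $\Theta_r\le Ce^{5b}$. Renaming $4r$ as $r$, we have shown that
\begin{equation}\label{e:Hupper}
H\bigl(r^2/(16\Lambda^2)\bigr)\le\log V(r)+C+b/4,\qquad0<r\le r_*.
\end{equation}

\emph{Conclusion.} By~\eqref{e:entropy}, \eqref{e:Hlower} and~\eqref{e:Hupper},
\[
\log V(R)\le\log V(r)+n\log(R/r)+C+b/2,\qquad r\le r_*,\quad r\le R\le2r_*.
\]
Taking $R=2r$ and the supremum over $x$ and $r$, we find $b\le C+b/2$. Hence $b\le C$, and~\eqref{e:holBG} holds for $R\le r_*$. Finally, apply~\eqref{e:balls} with $r=r_*/4$ and $m=\lceil16D/r\rceil+1$ to get $N_x(16D)\le CN_x(r_*)$. Together with~\eqref{e:BG}, this extends~\eqref{e:holBG} to the whole range.
\end{proof}

\section{Graded scales and the eigenvalue estimate}\label{s:graded}
We will apply Theorem~\ref{t:BG} to a multiple of a $k$-tuple of coexact eigenforms. Two more ingredients are needed: a bound for the curvature on small balls, and a lower bound for $N_x(4D)$. The first is the analogue for eigenforms of the weighted $H^2$ estimate of~\cite{GMSW}.

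\begin{lemma}[Weighted Bochner estimate for an eigenform]\label{l:local}
Let $\alpha$ be an eigenform of degree one, with eigenvalue $\lambda\le1$ and $\mean{|\alpha|^2}{M}=1$. Then
\begin{equation}\label{e:local}
r^2\mean{|d\alpha|^2}{B(x,r)}\le C\qquad\text{for }x\in M,\quad0<r\le2D.
\end{equation}
\end{lemma}
\begin{proof}
Let $\rho$ be Lipschitz. Testing $\nabla^*\nabla\alpha=\lambda\alpha-\Ric(\alpha)$ with $\rho^2\alpha$ gives
\[
\int_M\rho^2|\nabla\alpha|^2\le n\int_M\rho^2|\alpha|^2+\frac12\int_M\rho^2|\nabla\alpha|^2+2\int_M|\nabla\rho|^2|\alpha|^2.
\]
Absorb the middle term, take $\rho=(2r-\dist(x,\cdot))_+$, and use~\eqref{e:sup} and~\eqref{e:BG}.
\end{proof}

For the second ingredient, we first show that the holonomy of a large coexact form cannot stay close to $2\pi\mathbb Z$.

\begin{lemma}\label{l:trivial}
Let $\beta$ be a smooth real coexact one-form, and let $x\in M$. Suppose that $|\exp(i\int_\gamma\beta)-1|\le1/10$ for every loop $\gamma$ at $x$ of length at most $4D$. Then $\mean{|\beta|^2}{M}\le1$.
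\end{lemma}
\begin{proof}
Cover $M$ by finitely many balls $B(y_l,\epsilon)$, where $\epsilon\le D$ and $\epsilon\|\beta\|_{L^\infty}\le1/10$. Let $\zeta_l=\exp(i\int_{\gamma_l}\beta)$, with $\gamma_l$ a minimal geodesic from $x$ to $y_l$. A path $\gamma$ of length at most $2D$ from $x$ to $y\in B(y_l,\epsilon)$ can be closed up through $y_l$ to a loop of length at most $4D$. Therefore $|\zeta_l-\exp(i\int_\gamma\beta)|\le1/5$. We average the $\zeta_l$ with a partition of unity and normalize. This produces a smooth map $w:M\to S^1$ such that
\[
\Bigl|w(y)-\exp\Bigl(i\int_\gamma\beta\Bigr)\Bigr|\le\frac25
\]
for all $y\in M$ and all paths $\gamma$ from $x$ to $y$ of length at most $2D$.

The real form $\omega=-iw^{-1}dw$ is closed. Let $\sigma$ be a path of length at most $D$, and precede it by a minimal geodesic from $x$. Along $\sigma$, the argument of $\bar w\exp(i\int\beta)$ stays in $[-\frac12,\frac12]$. Hence $|\int_\sigma(\beta-\omega)|\le1$. By subdivision, $|\int_\sigma(\beta-\omega)|\le\len\sigma+1$ for every path $\sigma$. Running through a loop many times, we get $|\int_\sigma(\beta-\omega)|\le\len\sigma$ for every loop.

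Consequently, the Ma\~n\'e-type potential
\[
f(y)=\inf\Bigl\{\int_\gamma(\beta-\omega)+\len\gamma:\ \gamma\text{ a path from }x\text{ to }y\Bigr\}
\]
is finite. It satisfies $|f(y')-f(y)-\int_\sigma(\beta-\omega)|\le\len\sigma$ for every path $\sigma$ from $y$ to $y'$. So $f$ is Lipschitz and $|\beta-\omega-df|\le1$ almost everywhere. The result follows because $\beta$ is orthogonal to $\omega+df$.
\end{proof}

\begin{lemma}\label{l:count}
Let $\alpha^1,\dots,\alpha^k$ be smooth coexact one-forms, orthonormal for the probability measure $dy/v$. Suppose that $K>0$ and that $A=K(\alpha^1,\dots,\alpha^k)$ satisfies~\eqref{e:small}. Then $N_x(4D)\ge cK^k$ for all $x\in M$.
\end{lemma}
\begin{proof}
Let $W\subset\R^k$ be the open $1$-neighborhood of $S_x(4D)$, and let $W_m=W+\dots+W$ be its $m$-fold sum. The measure $|W|$ is comparable to $N_x(4D)$. By Theorem~\ref{t:BG},
\[
|W_4|\le CN_x(16D)\le CN_x(4D)\le C|W|.
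\]

We first apply Ruzsa's covering argument. Take a maximal set $\Pi\subset W_3$ for which the translates $s+W$, $s\in\Pi$, are disjoint. Then $\#\Pi\le C$ and, as $W$ is symmetric, $W_3\subset\Pi+W_2$. By induction, $W_{m+2}$ is covered by the translates of $W_2$ by sums of $m$ elements of $\Pi$. There are at most $(m+1)^{\#\Pi}$ such sums. Thus
\begin{equation}\label{e:poly}
|W_m|\le m^{C_1}|W|\qquad\text{for all }m\ge1,
\end{equation}
with $C_1=C_1(n,D)$.

Let $C_2=16^{C_1}$, and choose $j_0=j_0(n,D)\ge1$ so large that $\eta=C_2^{4^{-j_0}}-1$ satisfies $2\eta\sqrt{2C_2}\le1/10$. By~\eqref{e:poly} with $m=4^{2j_0}$, there is $j\in[j_0,2j_0)$ with $|W_{4^{j+1}}|\le C_2|W_{4^j}|$. Then there is $m\in[4^j,2\cdot4^j)$ with $|W_{m+1}|\le(1+\eta)|W_m|$. The set $E=W_m$ therefore satisfies
\begin{equation}\label{e:folner}
|E|\le CN_x(4D),\qquad|E+E|\le C_2|E|,\qquad|E\triangle(E+s)|\le2\eta|E|\quad(s\in W).
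\end{equation}

Let $h$ be the Fourier transform of the indicator function $1_E$, and let
\[
\Xi=\{a\in\R^k:\ |h(a)|^2\ge|E|^2/(2C_2)\}.
\]
The Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\frac{|E|^3}{C_2}\le\frac{|E|^4}{|E+E|}\le\|1_E*1_E\|_{L^2}^2=\frac1{(2\pi)^k}\int_{\R^k}|h|^4\le\frac{|\Xi|\,|E|^4}{(2\pi)^k}+\frac{|E|^3}{2C_2}.
\]
Hence $|\Xi|\ge c/|E|\ge c/N_x(4D)$.

On the other hand, let $a\in\Xi$ and $s\in S_x(4D)$. By~\eqref{e:folner}, $|e^{ia\cdot s}-1|\,|h(a)|\le2\eta|E|$, so that $|e^{ia\cdot s}-1|\le1/10$. Lemma~\ref{l:trivial} applies to $\beta=a\cdot A$ and gives $K|a|\le1$. Therefore $|\Xi|\le CK^{-k}$, and the lemma follows.
\end{proof}

\subsection{Splitting the scales}
We are ready for the main result.

\begin{theorem}\label{t:main}
Let $M$ be a closed connected Riemannian manifold of dimension $n\ge3$ and volume $v$ that satisfies~\eqref{e:class}. Then the estimates~\eqref{e:main} hold for $1\le k\le n-1$, with $c>0$ depending only on $n$ and $D$.
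\end{theorem}

Let us explain where the exponent comes from. Theorem~\ref{t:BG} is used twice. As $r\to0$, it bounds the admissible multiple $K$ by $Cv^{-1/k}$. For $r$ above a threshold of order $1/K$, it shows that balls have relative volume at least $cr^{n-k}$, which improves on the $cr^n$ given by~\eqref{e:BG}. This limits how much the curvature can concentrate.

\begin{proof}
Let $1\le k\le n$ and $\lambda=\lambda_k$. Since $v\le C$, we may assume that $\lambda<c_0$. Then there are coexact eigenforms $\alpha^1,\dots,\alpha^k$, orthonormal for $dy/v$, with eigenvalues at most $\lambda$. Put $\alpha=(\alpha^1,\dots,\alpha^k)$ and $F=d\alpha\ne0$. By~\eqref{e:sup} and the eigenvalue equations,
\begin{equation}\label{e:energy}
\|\alpha\|_{L^\infty}\le C,\qquad\|\delta F\|_{L^\infty}\le C\lambda,\qquad\int_M|F|^2\le k\lambda v.
\end{equation}

Define $K=\epsilon_0/\|F\|_*$, so that $A=K\alpha$ satisfies~\eqref{e:small}. Lemma~\ref{l:count}, Theorem~\ref{t:BG} with $R=4D$, and~\eqref{e:Nupper} give
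\begin{equation}\label{e:key}
K^kv\le C(1+Kr)^k\frac{|B(x,r)|}{r^n},\qquad x\in M,\quad0<r\le4D.
\end{equation}
Letting $r\to0$, we obtain
\begin{equation}\label{e:K}
K\le Cv^{-1/k}.
\end{equation}

For $\theta\in(0,1]$, we split the scales into
\[
J_1=\{j:\ r_j<\theta/K\},\qquad J_2=\{j:\ r_j\ge\theta/K\}.
\]
On $J_1$ we use the weighted estimate~\eqref{e:local}. It gives
\[
[F]_{x,J_1}\le C\sum_{j\in J_1}r_j\le C_3\theta/K.
\]
We fix $\theta=\min\{1,\epsilon_0/(2C_3)\}$, and then
\begin{equation}\label{e:J1}
[F]_{x,J_1}\le\tfrac12\|F\|_*.
\end{equation}

On $J_2$ we use the global energy. Write $B_j=B(x,r_j)$. By~\eqref{e:key},
\begin{equation}\label{e:vol}
|B_j|\ge c\,r_j^{n-k}v\qquad\text{for }j\in J_2.
\end{equation}
The first sum in $[F]_{x,J_2}$ equals $\int_M|F|w$, where $w=\sum_{j\in J_2}r_j^2|B_j|^{-1}1_{B_j}$. Since the balls are nested,
\[
\int_Mw^2\le2\sum_{i,j\in J_2,\ i\le j}\frac{r_i^2r_j^2}{|B_i|}\le C\sum_{i\in J_2}\frac{r_i^4}{|B_i|}.
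\]
We apply the Cauchy--Schwarz inequality to the first sum and estimate the second one directly. With~\eqref{e:energy} and~\eqref{e:vol}, this yields
\begin{equation}\label{e:J2}
[F]_{x,J_2}^2\le C\lambda v\sum_{j\in J_2}\frac{r_j^4}{|B_j|}\le C\lambda\sum_{j\in J_2}r_j^{4+k-n}\le C\lambda\,\Upsilon(K),
\end{equation}
where
\[
\Upsilon(K)=\begin{cases}1&\text{if }n-k\le3,\\ \log(2+K)&\text{if }n-k=4,\\ (1+K)^{n-k-4}&\text{if }n-k\ge5.\end{cases}
\]

Combining~\eqref{e:energy}, \eqref{e:J1} and~\eqref{e:J2}, we find
\[
\|F\|_*\le\tfrac12\|F\|_*+C\sqrt{\lambda\Upsilon(K)}+C\lambda.
\]
Since $\|F\|_*=\epsilon_0/K$ and $\lambda\le1$, it follows that
\begin{equation}\label{e:final}
\lambda\ge\frac c{K^2\Upsilon(K)}.
\end{equation}
Inserting~\eqref{e:K} and using $v\le C$ proves the bounds for $k\le n-1$.

Finally, let $k=n$. Enlarging the metric by a constant factor preserves the Ricci bound and lowers the eigenvalues, so we may assume from the start that $\diam M=D$. If $K\ge1$, then~\eqref{e:key} gives $|B(x,1/K)|\ge cv$ for every $x$. A minimal geodesic of length $D$ carries the centers of at least $K/2$ disjoint balls of radius $1/K$. Hence $K\le C$, and~\eqref{e:final} gives $\lambda_n\ge c$.
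\end{proof}

\section{Examples}\label{s:examples}
We now show that the exponents cannot be lowered, even under a two-sided Ricci bound.

\begin{theorem}\label{t:sharp}
Let $1\le k\le n-3$, or let $(n,k)=(3,1)$. There are closed $n$-manifolds with $|\Ric|\le n-1$, diameter at most $D(n)$ and volume $v\to0$, such that
\[
\lambda_k\le C(n)\,v^{\max\{2,n-k-2\}/k}.
\]
\end{theorem}

We give two families, with $m=n-k$ in both. In each of them a torus $T^k$ acts by isometries, and the test forms $\alpha^1,\dots,\alpha^k$ are dual to its generating Killing fields. Such forms are coclosed. A harmonic one-form is invariant under the action, so by Cartan's formula its value on each generator is constant. If these constants vanish, the forms $\alpha^\mu$ are coexact. In that case $\lambda_k$ is at most the largest value of $\int|d\beta|^2/\int|\beta|^2$ on their span.

\subsection{Torus bundles}
This family is classical~\cite{CC90,CC00,Ja2}. Fix a closed oriented Riemannian $m$-manifold $Y$ with $b_2(Y)\ge k$. For $m\ge3$ one may take the product of a surface of genus $k$ with $T^{m-2}$, and for $(n,k)=(3,1)$ one may take $T^2$. Let $\pi:M\to Y$ be a principal $T^k$-bundle whose $k$ real Euler classes are linearly independent. Choose connection forms $\eta^\mu$, and set
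\[
g_\epsilon=\pi^*g_Y+\epsilon^2\sum_\mu(\eta^\mu)^2.
\]
As $\epsilon\to0$, the curvature and diameter stay bounded, and $v$ is proportional to $\epsilon^k$.

The independence of the Euler classes gives $H^1(M;\R)=\pi^*H^1(Y;\R)$. So harmonic one-forms have zero periods on the fibers, and they vanish on the generators. The forms $\alpha^\mu=\epsilon\eta^\mu$ are pointwise orthonormal, with $|d\alpha^\mu|\le C\epsilon$. Hence $\lambda_k\le C\epsilon^2\le Cv^{2/k}$. A fixed rescaling gives $|\Ric|\le n-1$.

\subsection{Small regions of high curvature}
The second family adapts Anderson's gluing of a Riemannian Schwarzschild metric into a flat torus~\cite{An2}. Let $m\ge3$, and fix a flat torus $T^m$ containing $k$ disjoint Euclidean balls of radius $3$. For small $\epsilon>0$, consider the flat product of $T^m$ with $k$ circles of length $4\pi\epsilon/(m-2)$, with arc length coordinates $\tau_1,\dots,\tau_k$.

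Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Over the $\mu$th ball we use polar coordinates and replace $dr^2+r^2g_{S^{m-1}}+d\tau_\mu^2$ by
\[
\frac{dr^2}{f(r)}+r^2g_{S^{m-1}}+f(r)\,d\tau_\mu^2,\qquad f(r)=1-\chi(r)\Bigl(\frac\epsilon r\Bigr)^{m-2},\qquad r\ge\epsilon.
\]
The other $k-1$ circles are left unchanged. The period of $\tau_\mu$ equals $4\pi/f'(\epsilon)$, so the metric closes up smoothly at $r=\epsilon$, where the $\mu$th circle shrinks to a point.

For $r\le1$ the metric is the product of the Schwarzschild metric with a flat torus, and it is Ricci flat. Elsewhere it differs from the flat metric by $O(\epsilon^{m-2})$ in $C^2$. Thus $|\Ric|\le C\epsilon^{m-2}$. The diameter is bounded, and $v$ is comparable to $\epsilon^k$.

Each generator $\partial/\partial\tau_\mu$ has a zero, so its dual form $\alpha^\mu$ is coexact. These forms are pointwise orthogonal and satisfy $\int_M|\alpha^\mu|^2\ge c\epsilon^k$. Over the $\mu$th ball we have $\alpha^\mu=f\,d\tau_\mu$ and $|d\alpha^\mu|=|f'|$, while $d\alpha^\mu=0$ elsewhere. Therefore
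\[
\int_M|d\alpha^\mu|^2\le C\epsilon^k\int_\epsilon^2\frac{\epsilon^{2(m-2)}}{r^{2(m-1)}}\,r^{m-1}\,dr\le C\epsilon^k\epsilon^{m-2}.
\]
We conclude that $\lambda_k\le C\epsilon^{m-2}\le Cv^{(n-k-2)/k}$. Together with the first family, this proves Theorem~\ref{t:sharp}.

\begin{remark}
Two points are left open. When $n-k=4$ the exponent is optimal, but we do not know whether the logarithm in~\eqref{e:main} can be removed. When $k\ge2$ and $k\in\{n-2,n-1\}$, we do not claim that the exponent $2/k$ is optimal.
\end{remark}

\appendix
\section{Regularity of the weight}

\begin{lemma}\label{l:reg}
The density $u$ is smooth and positive for $t>0$, solves $\partial_tu=Lu$, and satisfies~\eqref{e:u}. For $t$ in a compact subset of $(0,\infty)$, it is comparable to $Q(z)$ and all its derivatives are $O(Q(z))$; these last constants may depend on $M$ and $A$. The function $U$ in the proof of Lemma~\ref{l:shift} has the properties stated there.
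\end{lemma}
\begin{proof}
For $a\in\R^k$, let $L_a$ be the operator on $M$ obtained from $L$ by replacing $\partial_\mu$ with $ia_\mu$. It is elliptic and depends polynomially on $a$, so its heat kernel $p^a_t(x,y)$ is smooth in $(t,x,y,a)$ for $t>0$. The Feynman--Kac--It\^o formula reads $\E_x[\phi(X_t)e^{ia\cdot Z_t}]=e^{tL_a}\phi(x)$ for functions $\phi$ on $M$. With $\hat Q(a)=\E e^{ia\cdot\xi}$, it gives
\[
u_t(y,z)=\frac1{(2\pi)^k}\int_{\R^k}p_t^a(x,y)\hat Q(a)e^{-ia\cdot z}\,da.
\]
Insert a smooth cutoff equal to $1$ on the compact support of $\hat Q$. This exhibits $u$ as the convolution in $z$ of $Q$ with a Schwartz function that depends smoothly on $(t,y)$. So $u$ is smooth, and $u$ and its derivatives are $O(Q)$. The equation $\partial_tu=Lu$ holds because $L$ is formally symmetric and commutes with translations in $z$.

For almost every $y$ we also have
\[
u_t(y,z)=p_t(x,y)\,\E[Q(z-Z_t)\mid X_t=y].
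\]
The density $Q$ satisfies
\[
|\partial_\mu Q|\le CQ,\qquad\sum_{s\in\Sigma}Q(z+s)\le C,\qquad Q(z-z')\ge cQ(z)Q(-z'),
\]
where $\Sigma$ is any separated set. This proves~\eqref{e:u} and $u_t(y,z)\ge cQ(z)u_t(y,0)$, first for almost every $y$ and then for all $y$ by continuity. The first two relations in~\eqref{e:u} show that $u>0$. The lower bound by a multiple of $Q$ now follows by compactness.

Finally, if $\phi(y,z)=\int_{\R^k}\phi_a(y)e^{ia\cdot z}\,da$, then
\[
U(t,x,z)=\int_{\R^k}(e^{tL_a}\phi_a)(x)\hat Q(a)e^{ia\cdot z}\,da.
\]
The integrand is smooth up to $t=0$ and is supported in $a\in[-4\kappa,4\kappa]^k$. This gives the properties of $U$.
\end{proof}

\end{document}
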